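\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newcommand\R{\mathbb{R}}
\newcommand\p{\partial}
\newcommand\eps{\varepsilon}
\newcommand\fs{\mathfrak{s}}
\newcommand\NN{\mathcal{N}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\sech}{sech}
\newtheorem*{theorem*}{Main Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Soliton resolution for gKdV near the cubic power]{Soliton resolution below three solitons and destruction of breathers for gKdV equations near the cubic power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the equation $\p_tu+\p_x(\p_x^2u+|u|^{p-1}u)=0$ for real $p\neq3$ close to $3$. We prove soliton resolution in the region $x>c_*t$ for all data in a given ball of $H^1$ whose mass stays below that of three solitons of speed $c_*$. The data need not be localized or close to solitons. The statement is false in the integrable case $p=3$ because of breathers, and we show that every breather of positive speed is destroyed when $p$ moves away from $3$. We also prove that a pair of solitons with equal asymptotic speeds, such as a pair with logarithmic distance, cannot have the same behavior in the opposite time direction. There a strictly faster soliton emerges, and it leaves the rest of the solution behind at a linear rate.
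\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the large time behavior of real solutions of
\begin{equation}\label{gkdv}
\p_tu+\p_x(\p_x^2u+|u|^{p-1}u)=0,\qquad t,x\in\R,
\end{equation}
where the real exponent $p$ is close to $3$. The local theory of \cite{KPV} applies in $H^1(\R)$ to this $\mathcal C^2$ nonlinearity. All $H^1$ solutions are global and bounded, since they preserve
\[
M(u)=\int u^2,\qquad E(u)=\int e(u),\qquad e(u)=\frac12u_x^2-\frac{|u|^{p+1}}{p+1}.
\]
The solitons are the solutions $\pm Q_c(x-ct-x_0)$, where $Q_c=c^{\frac1{p-1}}Q(\sqrt c\,\cdot)$ and $Q$ is the positive even $H^1$ solution of $Q''+Q^p=Q$.

For $p=3$, \eqref{gkdv} is the integrable (mKdV) equation, and $M(Q_c)=4\sqrt c$, $-6E(Q_c)=4c^{3/2}$. This equation also has the breathers
\begin{equation}\label{breather}
B_{\alpha,\beta}=2\sqrt2\,\p_x\arctan\frac{\beta\sin\big(\alpha(x+(\alpha^2-3\beta^2)t)\big)}{\alpha\cosh\big(\beta(x-vt)\big)},\qquad v=\beta^2-3\alpha^2,\quad\alpha,\beta>0.
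\end{equation}
They satisfy $M=8\beta$ and $-6E=vM$, and they are orbitally stable \cite{AM1,AM2}. The limit $\alpha=0$ is the double pole solution \cite{WO}, in which a soliton and an antisoliton of equal speeds separate logarithmically as $t\to\pm\infty$. Generic localized solutions of (mKdV) resolve into solitons, breathers and radiation \cite{CL}.

For $p\neq3$, the known descriptions concern solutions close to sums of solitons. They cover stability and asymptotic stability \cite{PW,MM1,MMT}, multi-solitons \cite{Ma,Fr}, and collisions in which one soliton is small or the two remain far apart \cite{Mi,MM2,MM3}. Nguy\~{\^e}n \cite{Ng} constructed pairs with logarithmic distance for all integers $p\geq3$, $p\neq5$, and Jendrej \cite{Je} proved that this distance is forced when $p>5$. For $p=4$, Nguy\~{\^e}n conjectured that such a pair splits linearly in the opposite time direction \cite[Remark 3]{Ng}. Behind this conjecture lies the general question of which structures a large solution can keep forever when the equation is not integrable.

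\subsection{Main results}
Near $p=3$ and below the mass of three solitons, only solitons remain.

\begin{theorem*}[Soliton resolution below three solitons]
Let $K,c_*,\theta>0$ and $m<12\sqrt{c_*}$. There exists $\delta>0$ such that the following holds for $0<|p-3|<\delta$. Let $u$ solve \eqref{gkdv} with $\|u(0)\|_{H^1}\leq K$ and $M(u)\leq m$. Then there exist $N\in\{0,1,2\}$, signs $\sigma_j$, speeds $c_j\geq c_*$ and $\mathcal C^1$ functions $x_j$ such that
\begin{equation}\label{main}
\Big\|u(t)-\sum_{j=1}^N\sigma_jQ_{c_j}(\cdot-x_j(t))\Big\|_{H^1(x>c_*t)}\to0,\qquad \dot x_j(t)\to c_j\qquad\mbox{as }t\to+\infty,
\end{equation}
with $x_1-x_2\to+\infty$ if $N=2$. Moreover,
\begin{equation}\label{lower}
\sum_{j=1}^N4\sqrt{c_j}\,(c_j-c_*)\geq-6E(u)-c_*M(u)-\theta .
\end{equation}
\end{theorem*}

For instance, let $u(0)$ be a breather with $27\alpha^2<5\beta^2$, and take $\frac49\beta^2<c_*<v$. Then \eqref{main} holds with $N\geq1$, so the breather turns into one or two solitons and a slower remainder. The next result applies to all breathers of positive speed.

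\begin{theorem}[Destruction of breathers]\label{th:br}
Let $\beta^2>3\alpha^2>0$. There exists $\delta>0$ such that for $0<|p-3|<\delta$, no solution of \eqref{gkdv} satisfies
\[
\inf_{\tau,y\in\R}\|u(t)-B_{\alpha,\beta}(\tau,\cdot-y)\|_{H^1}\leq\delta\qquad\mbox{for all }t\geq0 .
\]
\end{theorem}

Finally, we treat the level of mass and energy at which the logarithmic pairs lie.

\begin{theorem}[The two-soliton threshold]\label{th:thr}
There exists $\delta>0$ such that the following holds for $0<|p-3|<\delta$. If $M(u)=2M(Q)$ and $E(u)=2E(Q)$, then as $t\to+\infty$, either
\begin{enumerate}
\item[(i)] $\|u(t)-\sigma_1Q(\cdot-x_1(t))-\sigma_2Q(\cdot-x_2(t))\|_{H^1(\R)}\to0$ with $x_1-x_2\to+\infty$, or
\item[(ii)] \eqref{main} holds with $c_*=\frac12$, $N\geq1$, $c_1>1$, and $c_2<1$ if $N=2$.
\end{enumerate}
The solutions $u(t,x)$ and $u(-t,-x)$ cannot both satisfy {\rm(i)}.
\end{theorem}

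\begin{remark}
Near $p=3$, Theorem \ref{th:thr} confirms the mechanism predicted in \cite{Ng}: the collision is inelastic, one soliton comes out bigger, and it separates linearly from everything else. Our constants $\delta$ come from compactness arguments, so the case $p=4$ is not covered. We do not prove that $N=2$ in (ii), and we do not describe the region $x<c_*t$.
\end{remark}

\begin{remark}
Theorem \ref{th:br} is a dynamical analogue of the rigidity of sine-Gordon breathers \cite{De,BMW}. Virial obstructions to breathers that do not travel were found in \cite{MP}. The simulations in \cite{HRSY} show robust breather-like states for perturbations of (mKdV), and were taken as support for the existence of breathers for such equations. In the range of Theorem \ref{th:br}, these states can only be metastable.
\end{remark}

The proof has three ingredients. In Section \ref{s:rad}, we show that a limit, as $p\to3$, of solutions without radiation satisfies a Melnikov condition, and that breathers and the double pole violate it. We start from the classical perturbation formula for scattering data (see \cite{KN}). As in \cite{De,BMW}, the condition is tested at high frequency by means of complex singularities. In Section \ref{s:gap}, we cut an arbitrary solution into groups that travel coherently. This uses the monotonicity formulas of \cite{MM1,MMT,Ma} and the fact that for $p=3$ the flux of mass is essentially $-6e(u)$; see \cite{Ta} for another comparison of the transport of mass and energy. Section \ref{s:pair} treats two distant solitons with the linear estimate of \cite{PW}. The theorems are proved in Section \ref{s:end}.

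\subsection{Notation and standard identities}
We take $\frac52\leq p\leq\frac72$. After enlarging $K$, we may assume that $\sup_t\|u(t)\|_{H^1}\leq K$. Constants may depend on $K$. We set
\[
f(u)=|u|^{p-1}u,\qquad h(u)=-6e(u),\qquad\fs(u)=e(u)+\tfrac1{12}u^2,\qquad S(u)=\int\fs(u).
\]
For a smooth function $\chi(t,x)$, bounded together with its derivatives,
\begin{align}
\frac d{dt}\int\chi u^2&=\int(\chi_t+\chi_{xxx})u^2+\int\chi_x\Big(h(u)+\frac{2(p-3)}{p+1}|u|^{p+1}\Big),\label{mass}\\
\frac d{dt}\int\chi e(u)&=\int\chi_te(u)+\frac12\int\chi_{xxx}u_x^2-\int\chi_x\Big(\frac12(u_{xx}+f(u))^2+u_{xx}^2-f'(u)u_x^2\Big).\label{energy}
\end{align}

The local theory bounds $u_x$ in $L^4_tL^\infty_x$ on unit time intervals, and solutions are unique in this class. Also, \eqref{energy} bounds $u_{xx}$ in $L^2$ on unit squares. By compactness, if $p_n\to p$ and $u_n(0)\rightharpoonup u(0)$ in $H^1$, then $u_n(t)\rightharpoonup u(t)$ for all $t$. Along a subsequence, the convergence holds in $H^1_{\rm loc}$ for almost every $t$. A \emph{limit profile} of $u$ at $(t_n,x_n)$, where $t_n\to+\infty$, is such a limit of $u(t_n+\cdot,x_n+\cdot)$.

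A \emph{weight} is a function $\chi$ obtained from $\frac2\pi\arctan e^{\eps x}$, $0<\eps\leq\frac14$, by averaging translates over symmetric intervals finitely many times. It satisfies $|\chi'''|\leq\eps^2\chi'$. We write $\psi(x)=\frac2\pi\arctan e^{x/4}$.

By \eqref{mass} and \eqref{energy}, there are universal constants $\eta,c>0$ with the following property. If $\chi$ is a weight, $\frac14\leq\dot X\lesssim1$, and $\rho$ is $u^2$ or $\fs(u)$, then
\begin{equation}\label{mono}
\frac d{dt}\int\chi(x-X)\rho\leq-c\int\chi'(x-X)(u_x^2+u^2)+C\sup\{\chi'(x-X):|u(t,x)|>\eta\}.
\end{equation}
We take $\eta$ so small that $\fs(u)\geq c(u_x^2+u^2)$ wherever $|u|\leq\eta$.

\section{Solutions without radiation}\label{s:rad}
Fix $s\in(\frac12,1)$. For a solution $w$, consider the condition
\begin{equation}\tag{$D^-$}
\int_{x>st+y}(w^2+w_x^2)(t,x)\,dx\leq C_0e^{-y/4}\qquad\mbox{for all }t\leq0,\ y\geq0 .
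\end{equation}
We say that $w$ satisfies $(D^+)$ if $w(-t,-x)$ satisfies $(D^-)$.

We recall the real reflectionless solutions of (mKdV), see \cite{ZS,Hi,WO}. Such a solution has finitely many eigenvalues $\kappa_j$ with $\re\kappa_j>0$, counted with multiplicity. Each one carries the mass $4\re\kappa_j$ at the asymptotic speed $(\re\kappa_j)^2-3(\im\kappa_j)^2$. One eigenvalue gives a soliton. Up to sign and translations, two eigenvalues give one of the following:
\begin{itemize}
\item a breather or a double pole;
\item a soliton--antisoliton solution, which is \eqref{breather} with $\alpha=i\alpha'$, $0<\alpha'<\beta$;
\item the two-soliton of constant sign
\begin{equation}\label{same}
2\sqrt2\,\p_x\arctan\frac{\alpha'\sinh\big(\beta(x-(\beta^2+3\alpha'^2)t)\big)}{\beta\cosh\big(\alpha'(x-(3\beta^2+\alpha'^2)t)\big)}.
\end{equation}
\end{itemize}
In the last two cases the speeds are $(\beta\pm\alpha')^2$. As $\alpha'\to0$, the function \eqref{same} is within $o(1)$ in $H^1$ of two copies of $Q_{\beta^2}$ at distance at least $\beta^{-1}\log(\beta/\alpha')$, uniformly in $t$.

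\begin{proposition}[Limits as $p\to3$]\label{p:lim}
Let $p_n\to3$. Let $w_n$ be solutions with exponent $p_n$, bounded in $H^1$, which satisfy $(D^-)$ with the same $C_0$. Assume that $w_n(0)\rightharpoonup U(0)$, where $U$ solves {\rm(mKdV)}.
\begin{enumerate}
\item[(a)] $U$ is reflectionless. Each of its eigenvalues has speed at least $s$, hence mass at least $4\sqrt s$.
\item[(b)] Assume also that $p_n\neq3$ and that $w_n$ satisfies $(D^+)$ with the same $C_0$. Then $U$ is neither a breather nor a double pole. If $U$ is a soliton--antisoliton solution with $M(U)\leq12$, then $\alpha'\geq\alpha_0$, where $\alpha_0>0$ depends only on $s$.
\end{enumerate}
\end{proposition}

\subsection{The reflection coefficient}
Let $w$ satisfy $(D^-)$ and set $q=w/\sqrt2$. Then
\[
q_t+q_{xxx}+6q^2q_x=-(p-3)\p_xg_p(q),\qquad g_p(q)=2q^3\,\frac{|\sqrt2q|^{p-3}-1}{p-3}.
\]
On bounded sets, $|g_p'(q)|\lesssim|q|$ uniformly in $p$, and $g_p\to g_3=2q^3\log|\sqrt2q|$ in $\mathcal C^1$ as $p\to3$. Consider the Zakharov--Shabat system
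\[
\p_x\varphi=\begin{pmatrix}\kappa/2&q\\-q&-\kappa/2\end{pmatrix}\varphi .
\]
Its nonzero solutions satisfy $|\p_x\log|\varphi||\leq\frac12|\re\kappa|$.

Let $\re\kappa>0$. Since $q\in L^2$, the Volterra equations define the decaying solutions $\varphi^-\sim e^{\kappa x/2}(1,0)$ at $-\infty$ and $\varphi^\sharp\sim e^{-\kappa x/2}(0,1)$ at $+\infty$. They are analytic in $\kappa$ and continuous in $q\in L^2$, and $|\varphi^-|\leq|e^{\kappa x/2}|$. The eigenvalues are the zeros of $a=\det(\varphi^-,\varphi^\sharp)$.

For $t\leq0$ and $\re\kappa\leq\frac1{10}$, condition $(D^-)$ also defines $\varphi^+\sim e^{\kappa x/2}(1,0)$ at $+\infty$, with $|\varphi^+|\lesssim|e^{\kappa x/2}|$ for $x\geq st$. Hence
\begin{equation}\label{jost}
|\varphi^-||\varphi^+|\lesssim e^{\re\kappa\,\max(x,st)}\qquad\mbox{for }t\leq0,\quad0<\re\kappa\leq\tfrac1{10}.
\end{equation}
Define
\[
b=\det(\varphi^-,\varphi^+),\qquad Z=e^{-\kappa^3t}(\varphi_1^-\varphi_1^++\varphi_2^-\varphi_2^+),\qquad F(t,\kappa)=\int Z\,\p_xg_p(q)\,dx .
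\]
The functional $e^{-\kappa^3t}b$ is conserved by (mKdV), and its gradient with respect to $q$ is $Z$. Mollifying $q$ in $x$ and passing to the limit, we get
\[
\p_t(e^{-\kappa^3t}b)=-(p-3)F .
\]
By \eqref{jost}, $(D^-)$ and $\re(\kappa^3)\leq(\re\kappa)^3$, we have $|e^{-\kappa^3t}b|+|F|\lesssim e^{t\re\kappa/3}$ for $t\leq0$. Therefore
\begin{equation}\label{bminus}
b(0,\kappa)=-(p-3)\int_{-\infty}^0F(t,\kappa)\,dt,\qquad0<\re\kappa\leq\tfrac1{10}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{p:lim}{\rm(a)}]
The solution $U$ satisfies $(D^-)$, so $b=0$ by \eqref{bminus} with $p=3$. Thus $\varphi^+=\varphi^-/a$, which extends $\varphi^+$ meromorphically to all $\kappa$. Since $a\to1$ as $|\kappa|\to\infty$ with $\re\kappa\geq\frac1{10}$, the function $e^{-\kappa x/2}\varphi^+$ is bounded near $\kappa=\infty$. Hence it is rational in $\kappa$. At its poles, $a\varphi^+=\varphi^-$ is tied to $\varphi^\sharp$ by norming constants independent of $x$. This is the reflectionless case of the inverse problem. Letting $t\to-\infty$ in $(D^-)$ shows that all the speeds are at least $s$.
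\end{proof}

Suppose that $w$ also satisfies $(D^+)$. Then $b(0,\cdot)$ is analytic and bounded for $|\re\kappa|\leq\frac1{10}$. By symmetry, $b(0,\kappa)=(p-3)\int_0^\infty F\,dt$ for $-\frac1{10}\leq\re\kappa<0$. By the three lines theorem, $b(0,\cdot)/(p-3)$ is bounded in the whole strip in terms of $K$ and $C_0$.

In the setting of (b), $w_n(0)$ converges strongly in $L^2$ by $(D^\pm)$. So does $w_n(t)$, by conservation of mass. Hence the corresponding functions $F$ converge. By Montel's theorem, $U$ is \emph{silent} in the following sense: with $F$ formed from $U$ and $g_3$, the two functions
\begin{equation}\label{silent}
-\int_{-\infty}^0F\,dt\quad(\re\kappa>0),\qquad\int_0^\infty F\,dt\quad(\re\kappa<0)
\end{equation}
are restrictions of one bounded analytic function on $|\re\kappa|<\frac1{10}$.

\subsection{Breathers are not silent}\label{s:br}
We scale to $\beta=1$. This changes the width of the strip, and replaces $g_3$ by a multiple of $g=q^3(\log|q|+c_0)$ for some constant $c_0$. Set
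\[
y=x-vt,\quad r=x+(\alpha^2-3)t=y-2(1+\alpha^2)t,\quad P=\frac{\sin\alpha r}{\alpha},\quad\tau_\pm=\cosh y\pm iP .
\]
The explicit formulas for two-solitons and their Jost solutions read
\begin{equation}\label{explicit}
q=-i\p_x\log\frac{\tau_+}{\tau_-}=\frac{2(P'\cosh y-P\sinh y)}{\cosh^2y+P^2},\qquad Z=e^{\kappa x-\kappa^3t}\,\frac{\tilde\tau_+\tilde\tau_-}{\tau_+\tau_-}.
\end{equation}
Here the tilde means that $y\pm i\alpha r$ is increased by $\log\frac{\kappa-\kappa_\pm}{\kappa+\kappa_\pm}$, where $\kappa_\pm=1\pm i\alpha$. Indeed, $\varphi_1\pm i\varphi_2=e^{\kappa x/2}\tilde\tau_\pm/\tau_\pm$ defines a solution proportional to both $\varphi^-$ and $\varphi^+$.

Let $\Omega=v\kappa-\kappa^3$ and $t_\alpha=\frac{\pi}{4\alpha(1+\alpha^2)}$. Then $F(t+2t_\alpha)=-e^{2\Omega t_\alpha}F(t)$. For $n>0$ large, choose
\[
\kappa=-i\xi,\qquad\xi>0,\qquad\xi^3+v\xi=2(1+\alpha^2)n,\qquad\mbox{so that}\quad e^{\kappa x-\kappa^3t}=e^{-i\xi y+in(r-y)} .
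\]
If $n/\alpha$ is an odd integer, then $e^{2\Omega t_\alpha}=-1$. Summing the geometric series in \eqref{silent}, we find a pole at this $\kappa$ unless
\[
J_\alpha(n):=\int_{-t_\alpha}^{t_\alpha}F(t,\kappa)\,dt
\]
vanishes. The next lemma therefore shows that breathers are not silent.

\begin{lemma}\label{l:J}
For each $\alpha>0$, we have $J_\alpha(n)\neq0$ when $n/\alpha$ is a large odd integer.
\end{lemma}

\begin{proof}
\textbf{step 1} Reduction to residues. Let $\mathcal L\phi=\phi_t+\phi_{xxx}+6(q^2\phi)_x$. The function $Z$ solves the adjoint equation $Z_t+Z_{xxx}+6q^2Z_x=0$. A direct computation gives
\[
\mathcal L\big(q\log|q|+(c_0+\tfrac34)q\big)=4\p_xg(q)+\Sigma,\qquad\Sigma=\frac{3q_xq_{xx}}q-\frac{q_x^3}{q^2}+5q^2q_x .
\]
The real zeros of $q$ are simple. Near them, the distribution $\Sigma$ is the mean of its boundary values from $\im r>0$ and $\im r<0$, because the same holds for $\log|q|$ up to a constant. So we may replace $\p_xg(q)$ by $-\frac14\Sigma$ in $J_\alpha(n)$.

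For real $y$, the function $Z\Sigma$ is meromorphic and $\frac\pi\alpha$-periodic in $r$, and it decays as $\im r\to+\infty$. Modulo the period, it has two poles in $\im r\geq0$. They are the zero $r_\infty$ of $\tau_+$ and the real zero $r_0$ of $q$:
\[
r_\infty=\frac i\alpha\operatorname{arsinh}(\alpha\cosh y),\qquad\tan\alpha r_0=\alpha\coth y .
\]
Let $R_\infty(y)$ and $R_0(y)$ be the corresponding residues. Then
\begin{equation}\label{Jres}
J_\alpha(n)=-\frac{\pi i}{4(1+\alpha^2)}\Big(\int R_\infty\,dy+\frac12\int R_0\,dy\Big).
\end{equation}

\textbf{step 2} Choice of contours. Any two of the functions $\tau_+$, $\tau_-$, $P'\cosh y-P\sinh y$ can vanish together only where $\cosh y=0$. Hence $R_\infty$ is analytic for $-\frac\pi2<\im y\leq0$. Up to an entire factor, $R_0$ is a rational function of $e^y$ and of $e^{2i\alpha r_0}=\frac{\tanh y+i\alpha}{\tanh y-i\alpha}$. For large $n$ it contains a high power of the latter, so it is regular where $\tanh y=-i\alpha$. Thus its only singularity in a neighborhood of the strip $-\frac\pi2\leq\im y\leq0$ is $y=-\frac{i\pi}2$.

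Write $y=-\frac{i\pi}2+\varsigma$. Modulo the period,
\begin{align*}
r_\infty&=\alpha^{-1}\arcsin(\alpha\sinh\varsigma)=\varsigma+\tfrac16(1+\alpha^2)\varsigma^3+O(\varsigma^5),\\
r_0&=\alpha^{-1}\arctan(\alpha\tanh\varsigma)=\varsigma-\tfrac13(1+\alpha^2)\varsigma^3+O(\varsigma^5).
\end{align*}
Take $c>0$ small. We move the first integral in \eqref{Jres} to $\im\varsigma=c\min(|\re\varsigma|,1)$, and the second to $\im\varsigma=-c\min(|\re\varsigma|,1)$. Both contours are modified in $|\varsigma|\leq1/\xi$ so as to pass above $0$. Outside this disc, on the respective contours,
\begin{equation}\label{descent}
\im(r_\infty-\varsigma)\gtrsim\min(|\varsigma|^3,|\varsigma|),\qquad\im(r_0-\varsigma)\gtrsim\min(|\varsigma|^3,1).
\end{equation}
Near $0$ this follows from the expansions. Away from $0$, use $\sinh(\alpha\im r_\infty)\geq\alpha\cosh(\re\varsigma)\sin(\im\varsigma)$, and $r_0'\leq\sech^2\varsigma$ for real $\varsigma$. At infinity, the factors multiplying $e^{-i\xi y+in(r-y)}$ are $O(n^Ce^{C|\varsigma|})$ in $R_\infty$ and $O(n^Ce^{-|\varsigma|})$ in $R_0$. This justifies the deformation. It also shows that the region outside a fixed neighborhood of $\varsigma=0$ contributes $O(e^{-n\pi/2-c'n})$ for some $c'>0$.

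\textbf{step 3} The limit $n\to\infty$. Let $(x_*,t_*)$ be the complex point where $\varsigma=r=0$. Set $X=\kappa(x-x_*)$ and $T=\kappa^3(t-t_*)$. To leading order, $\tau_+$ is a multiple of $X^3+12T$, $\tau_-$ is a multiple of $X$, and the tilde is the shift $(X,T)\mapsto(X-2,T+\frac23)$. After division by nonzero constants, $q$, $\Sigma$ and $Z$ therefore converge to
\begin{gather*}
\hat q=\p_X\log\frac{X^3+12T}X,\qquad\hat\Sigma=\frac{3\hat q_X\hat q_{XX}}{\hat q}-\frac{\hat q_X^3}{\hat q^2}-5\hat q^2\hat q_X,\\
\hat Z=e^{X-T}\Big(1-\frac2X-\frac{6(X-2)^2}{X^3+12T}\Big).
\end{gather*}
The two curves of poles become $T=-X^3/12$ and $T=X^3/6$. On both curves, $\operatorname{Res}_r(\cdot)\,dy$ is the same constant multiple of $\operatorname{Res}_X(\cdot)\,dT$.

We expand at $(X+\zeta,T)$, with $(X,T)$ on the curve. Put $\Pi=1-\frac4X+\frac8{X^2}-\frac8{X^3}$. On $T=-X^3/12$,
\begin{gather*}
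\hat q=\frac1\zeta+\frac{2\zeta}{3X^2}-\frac{\zeta^2}{X^3}+\frac{10\zeta^3}{9X^4}+O(\zeta^4),\qquad\hat\Sigma=\frac8{X^2\zeta^2}-\frac4{X^3\zeta}-\frac{40}{3X^4}+O(\zeta),\\
e^{T-X}\hat Z=-2\Big(1-\frac2X\Big)^2\Big(\frac1\zeta+\frac{2\zeta}{3X^2}\Big)-\Pi+O(\zeta^2).
\end{gather*}
On $T=X^3/6$,
\[
\hat\Sigma=-\frac2{X^2\zeta^2}-\frac4{X^3\zeta}+O(1),\qquad e^{T-X}\hat Z=\Pi+\Big(\Pi+\frac8{X^4}\Big)\zeta+O(\zeta^2).
\]
Taking residues and multiplying by $dT$, we find that $J_\alpha(n)$ is a nonzero multiple of $I_\infty+\frac12I_0+o(1)$, where
\begin{align*}
I_\infty&=\frac1{2\pi i}\int e^{X+X^3/12}\Big(\frac1X-\frac8{X^3}+\frac8{X^4}\Big)dX,\\
I_0&=\frac1{2\pi i}\int e^{X-X^3/6}\Big(1-\frac2X+\frac8{X^3}-\frac8{X^4}\Big)dX .
\end{align*}
Since $X\sim-i\xi\varsigma$, both contours pass to the right of $0$. We orient both upwards. Their ends may be taken in the directions $\pm\frac\pi3$ for $I_\infty$ and $\pm\frac{2\pi}3$ for $I_0$.

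To justify the passage to the limit, note that near $\varsigma=0$ each amplitude is an analytic function of $(\varsigma,1/\kappa)$ times powers of $\varsigma$ and $\kappa$. After normalization it converges for fixed $\kappa\varsigma$, so it is $O(|X|^C)$ on the contour. By \eqref{descent}, the normalized integrands are then $O(e^{C|X|-c'|X|^3})$.

\textbf{step 4} The constant. We remove the powers $X^{-4},X^{-3},X^{-2}$ by integration by parts. The two brackets become $-\frac1X-\frac23-\frac23X$ and $\frac2X-\frac13-\frac43X$. With $a_1=4^{1/3}$ and $a_2=2^{1/3}$, this gives
\begin{align*}
I_\infty&=-\int_{-a_1}^\infty\Ai-\frac23a_1\Ai(-a_1)+\frac23a_1^2\Ai'(-a_1),\\
I_0&=2\int_{-\infty}^{a_2}\Ai-\frac13a_2\Ai(a_2)-\frac43a_2^2\Ai'(a_2).
\end{align*}
The Maclaurin series of $\Ai$, together with $\int_0^\infty\Ai=\frac13$ and $\int_{-\infty}^0\Ai=\frac23$, gives the following values within $10^{-4}$:
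\begin{align*}
\int_{-a_1}^\infty\Ai&=1.0950,&\Ai(-a_1)&=0.4346,&\Ai'(-a_1)&=0.3699,\\
\int_{-\infty}^{a_2}\Ai&=0.9332,&\Ai(a_2)&=0.0984,&\Ai'(a_2)&=-0.1253.
\end{align*}
Hence $I_\infty>-0.94$ and $I_0>2.08$, so $I_\infty+\frac12I_0>0.1$.
\end{proof}

\subsection{End of the proof of Proposition \ref{p:lim}}
We turn to the double pole, for which $\alpha=0$ and $P=r$. Define $J_0(n)$ by \eqref{Jres} on the contours of step 2, with $r_\infty=\sinh\varsigma$ and $r_0=\tanh\varsigma$. Steps 3 and 4 apply unchanged, so we may fix a large $n$ with $J_0(n)\neq0$. The bounds of step 2 are uniform for $0\leq\alpha\leq1$. Therefore $J_\alpha(n)\to J_0(n)$ as $\alpha\to0$ with $n/\alpha$ odd.

Let $\phi_\alpha=e^{-\Omega t}F=-\int g(q)\,e^{-\Omega t}Z_x\,dy$, with $\kappa$ near $-i\xi$ and $|\re\kappa|\leq\frac1{10}$. We claim that
\begin{equation}\label{slow}
|\p_t^2\phi_\alpha|\lesssim\langle t\rangle^{-3/2}\qquad\mbox{for }|t|\leq t_\alpha,\quad0\leq\alpha\leq1,
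\end{equation}
where $t_\alpha=\infty$ if $\alpha=0$. At fixed $y$, we have $\p_t=-2(1+\alpha^2)\p_r$. By \eqref{explicit}, each derivative in $r$ gains a factor $\langle P\rangle^{-1}$. So the second derivative of the integrand is bounded by $C\langle P\rangle^{-2}\min(1,\langle P\rangle e^{-|y|})^2e^{|y|/10}$. For $|y|\leq|t|\leq t_\alpha$, $\langle P\rangle$ is comparable to $\langle t\rangle$. The region $|y|\geq|t|$ contributes $O(e^{-|t|})$. This proves \eqref{slow}.

By periodicity, $J_\alpha(n)=\Omega^{-2}\int_{-t_\alpha}^{t_\alpha}e^{\Omega t}\p_t^2\phi_\alpha\,dt$. Dominated convergence gives
\[
J_0(n)=\Omega^{-2}\int_\R e^{\Omega t}\p_t^2\phi_0\,dt .
\]
Two integrations by parts in \eqref{silent} show that this is the jump between the two functions at $\kappa=-i\xi$. Hence the double pole is not silent.

Finally, suppose that there are silent soliton--antisoliton solutions with speeds at least $s$, mass at most $12$, and $\alpha'\to0$. Silence is invariant under translations, so we may take them in the form \eqref{breather}. They then satisfy $(D^\pm)$ uniformly, with $\frac12$ in place of $s$. By the three lines theorem, the functions \eqref{silent} are uniformly bounded in the strip. A subsequence therefore converges to a silent double pole. This contradiction completes the proof of (b). \qed

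\section{Decomposition into coherent groups}\label{s:gap}
A speed $\lambda\geq\frac12$ is a \emph{gap} of $u$ if $\|u(t)\|_{H^1(|x-\lambda t|<\nu t)}\to0$ as $t\to+\infty$, for some $\nu>0$.

\begin{proposition}[Gaps and groups]\label{p:gap}
Let $s'\in(\frac12,1)$ and let $\gamma>0$ be small. There exist a weight $\psi_\gamma$ and $\delta>0$ such that the following holds for $|p-3|<\delta$ and $M(u)\leq12$. The solution $u$ has gaps $s'<\lambda_1<\dots<\lambda_I\lesssim1$ with
\[
\lambda_1\leq s'+30\gamma,\qquad\lambda_{i+1}-\lambda_i\leq54\gamma,\qquad\|u(t)\|_{H^1(x>\lambda_It)}\to0 .
\]
Let $\omega_i=\psi(x-\lambda_it)-\psi(x-\lambda_{i+1}t)$. For $t$ large and all $X\in\R$,
\begin{align}
\int\big(\psi_\gamma(x-X)-\psi(x-\lambda_it)\big)\big(h(u)-\lambda_iu^2\big)&\leq C\gamma,\label{upper}\\
\Big|\int\omega_i\,\psi_\gamma(x-X)\big(h(u)-\lambda_iu^2\big)\Big|&\leq C\gamma,\label{aligned}
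\end{align}
where $C$ does not depend on $\gamma$.
\end{proposition}

In view of \eqref{mass}, the estimate \eqref{aligned} means that every part of the group $\omega_iu$ moves at a speed close to $\lambda_i$.

\subsection{Consequences of monotonicity}
The two lemmas below follow the method of \cite{MM1,LM}.

\begin{lemma}\label{l:empty}
Let $\frac14<\lambda'<\lambda''$. Assume that $|u|\leq\eta$ for $\lambda't\leq x\leq\lambda''t$ and $t$ large. Then $u(t)$ tends to $0$ in $H^1$ on every smaller cone. Moreover, for $\lambda\in(\lambda',\lambda'')$ and $\rho=u^2$ or $\fs(u)$, the quantity $\int\psi(x-\lambda t)\rho$ converges, and $\int\psi'(x-\lambda t)(u^2+u_x^2)$ is integrable in $t\geq0$.
\end{lemma}

\begin{proof}
The last two statements follow from \eqref{mono}. Let $L(\lambda)$ be the limit for $\rho=\fs(u)$, and let $\lambda'<\lambda_1<\lambda_2<\lambda''$. Apply \eqref{mono} on the segment of speed $\frac14$ from $(t,\lambda_2t)$ to the ray of speed $\lambda_1$, and let $t\to\infty$. This gives $L(\lambda_1)\leq L(\lambda_2)$. On the other hand, $L(\lambda_1)-L(\lambda_2)\gtrsim\limsup\|u(t)\|^2_{H^1(\lambda_1t,\lambda_2t)}$.
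\end{proof}

\begin{lemma}[Exponential tails]\label{l:tail}
Let $\lambda^-<\lambda^+$ be gaps, and let $X_\pm(t)\in[\lambda^-t,\lambda^+t]$. Assume that for $t,t'$ large and $x\in[\lambda^-t',\lambda^+t']$, we have $|u(t',x)|\leq\eta$ whenever
\[
t'\leq t,\quad x\geq X_+(t)+s(t'-t)+Y,\qquad\mbox{or}\qquad t'\geq t,\quad x\leq X_-(t)+s(t'-t)-Y .
\]
Then there is $C_0=C_0(K,Y)$ such that for $y\geq0$,
\begin{equation}\label{tails}
\limsup_{t\to+\infty}\Big(\int_{\lambda^-t}^{X_-(t)-y}+\int_{X_+(t)+y}^{\lambda^+t}\Big)(u^2+u_x^2)\leq C_0e^{-y/4}.
\end{equation}
Limit profiles at $X_+(t_n)$ satisfy $(D^-)$, and limit profiles at $X_-(t_n)$ satisfy $(D^+)$.
\end{lemma}

\begin{proof}
Follow the line of speed $\frac14$ backwards from $(t,X_+(t)+y)$ until it meets the ray of speed $\lambda^+$. This happens at a time comparable to $t$. At time $t'$ on this segment, the set $\{|u|>\eta\}$ is at distance at least $\min(y-Y+\frac14(t-t'),ct)$. By \eqref{mono} and Lemma \ref{l:empty},
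\[
\int\big(\psi(x-X_+(t)-y)-\psi(x-\lambda^+t)\big)\fs(u(t))\leq Ce^{(Y-y)/4}+o(1).
\]
This bounds the right tail. The same argument, with $(t,X_+(t))$ replaced by $(t+\tau,X_+(t)+s\tau)$ for $\tau\leq0$, gives $(D^-)$. For the left tail and $(D^+)$, follow the line of speed $\frac14$ forwards from $(t,X_-(t)-y)$ to the ray of speed $\lambda^-$.
\end{proof}

\subsection{Opening a gap}
Let $\eps>0$ be very small in terms of $\gamma$ and $K$. Let $\psi_0=\frac2\pi\arctan e^{\eps x}$. Let $\psi_{j+1}$ be the average of $\psi_j(\cdot-y)$ over $|y|\leq Y_j$, where $Y_j$ is large in terms of $\psi_j$, $\eps$ and $K$. For $\lambda_0\geq\frac12+24\gamma$, set
\[
m_j(t,X)=\int\psi_j(x-X)u^2,\qquad H_j(t,X)=\int\psi_j(x-X)h(u),\qquad\Phi_j=H_j-\lambda_0m_j+\gamma m_j^2 .
\]
With mean and variance taken over $[X-Y_j,X+Y_j]$, we have
\begin{equation}\label{var}
\Phi_{j+1}(t,X)=\operatorname{mean}\Phi_j-\gamma\operatorname{Var}m_j .
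\end{equation}
For $\delta$ small, \eqref{mass} gives
\begin{equation}\label{law}
|\p_tm_j+\p_XH_j|\leq\eps|\p_Xm_j| .
\end{equation}

\begin{lemma}\label{l:cone}
Let $\eps^{2/3}\leq\nu\leq\eps^{1/2}$. Assume that $\Phi_j\leq A+\eps$ on a closed set $\mathcal O$ which contains $\{t_0\}\times[X_*-Y_j,X_*+Y_j]$, and that $\Phi_{j+1}(t_0,X_*)\geq A-\eps$. Then there exist $\lambda\in[\lambda_0-24\gamma,\lambda_0]$ and $X_0$, with $|X_0-X_*|\leq\frac14Y_j$, such that the following holds. Let
\[
X(t)=X_0+\lambda(t-t_0),\qquad Y(t)=\tfrac14Y_j+\nu(t-t_0).
\]
For $t\geq t_0$, as long as the cone $|x-X(t)|\leq Y(t)$ stays in $\mathcal O$,
\[
|u(t,x)|\leq\eta\quad\mbox{for }|x-X(t)|\leq\tfrac14Y(t),\qquad\Phi_j(t,X(t))\geq A-8\eps .
\]
\end{lemma}

\begin{proof}
We drop the index $j$ from $m,H,\Phi$. By \eqref{var}, $\operatorname{Var}m\leq2\eps/\gamma$, and the mean of $A+\eps-\Phi\geq0$ is at most $2\eps$. So there is $X_0$ with $|X_0-X_*|\leq\frac14Y_j$ and $\Phi(t_0,X_0)\geq A-7\eps$. Since $m$ is monotone in $X$,
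\begin{equation}\label{init}
m(t_0,X_*-\tfrac12Y_j)-m(t_0,X_*+\tfrac12Y_j)\lesssim\sqrt{\eps/\gamma}.
\end{equation}
Set $m_*=m(t_0,X_0)$, $\lambda=\lambda_0-2\gamma m_*$ and $\vartheta=H-\lambda m$. Then $\Phi=\vartheta+\gamma(m-m_*)^2-\gamma m_*^2$, so
\begin{equation}\label{parab}
\vartheta+\gamma(m-m_*)^2\leq\vartheta(t_0,X_0)+8\eps\qquad\mbox{on }\mathcal O .
\end{equation}

We bootstrap the bound $|u|\leq\eta$ for $|x-X(t)|\leq\frac14Y(t)$. We have $\lambda u^2-h(u)=6\fs(u)+(\lambda-\frac12)u^2$. Hence, while the bound holds, \eqref{mono} gives, for $Y_j$ large,
\begin{equation}\label{along}
\vartheta(t,X(t))\geq\vartheta(t_0,X_0)-\eps .
\end{equation}
This implies the stated lower bound on $\Phi$.

Now consider
\[
D(t)=\int_0^{Y(t)}\big(m(t,X(t)-y)-m(t,X(t)+y)\big)dy,\qquad d_\pm=m(t,X(t)\pm Y(t))-m_* .
\]
By \eqref{law}, and then by \eqref{parab} and \eqref{along},
\begin{align*}
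\dot D&\leq\vartheta(X-Y)+\vartheta(X+Y)-2\vartheta(X)+\nu(d_--d_+)+12\eps\\
&\leq\sum_\pm\big(\nu|d_\pm|-\gamma d_\pm^2\big)+30\eps\leq\frac{\nu^2}{2\gamma}+30\eps .
\end{align*}
Together with \eqref{init} and $\dot Y=\nu$, this gives $D\lesssim\gamma^{-1}\eps^{1/3}Y$. The integrand in $D$ is nonnegative and increases with $y$. Therefore
\[
\int_{|x-X(t)|\leq Y(t)/3}u^2\lesssim\gamma^{-1}\eps^{1/3}.
\]
For $\eps$ small, the $H^1$ bound now gives $|u|\leq\frac12\eta$ for $|x-X(t)|\leq\frac14Y(t)$. This closes the bootstrap.
\end{proof}

\subsection{Proof of Proposition \ref{p:gap}}
Choose $\Lambda$ and then $V$ large in terms of $K$. Then $e(u)+\Lambda u^2\gtrsim u^2+u_x^2$. By \eqref{mass} and \eqref{energy}, $\int\psi(x-X-Vt)(e(u)+\Lambda u^2)$ is nonincreasing for each $X$. Hence $\|u(t)\|_{H^1(x>2Vt)}\to0$. We set $\psi_\gamma=\psi_J$, where $J$ is a large multiple of $1/\eps$.

\smallskip
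\textbf{step 1} The gaps. Let $\lambda_0=s'+30i\gamma\leq3V$, $i\geq1$, and let $A_j=\limsup_{t\to+\infty}\sup_X\Phi_j$. This sequence is bounded in terms of $K$, and it is nonincreasing by \eqref{var}. Thus $A_{j+1}>A_j-\frac\eps2$ for some $j<J$. Apply Lemma \ref{l:cone} with $A=A_j$, $\nu=\eps^{1/2}$ and $\mathcal O=\{t\geq T\}$, for $T$ large. Call $\lambda_i$ the resulting speed. By Lemma \ref{l:empty}, $u\to0$ in $H^1(|x-\lambda_it|<\frac16\eps^{1/2}t)$. In particular, $\lambda_i$ is a gap.

For $t$ large and all $X$, we have $\Phi_j(t,X)\leq\Phi_j(t,X(t))+9\eps$. Since $\Phi_j=H_j-\lambda_im_j+O(\gamma)$, this is \eqref{upper} with $\psi_j$ in place of $\psi_\gamma$. Averaging over translates gives \eqref{upper}.

\smallskip
\textbf{step 2} The reverse inequality. Let $\tilde\Phi_j(t,X)$ be the value at $(-t,-X)$ of the function $\Phi_j$ associated with the solution $u(-t,-x)$ and with $\lambda_0=\lambda_{i+1}+30\gamma$. Then
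\[
\tilde\Phi_j=\mbox{const}-(H_j-\lambda_im_j)+O(\gamma).
\]
Let $\tilde A_j$ be the upper limit, as $t\to+\infty$, of the supremum of $\tilde\Phi_j$ over $\lambda_it\leq X\leq\lambda_{i+1}t$. Both ends of this interval lie in gaps, so $\tilde A_j$ does not change if we widen it by $\frac1{10}\eps^{1/2}t$ on each side. Let $\mathcal O$ be the widened sector, restricted to $t\geq T$. As in step 1, $\tilde A_{j+1}>\tilde A_j-\frac\eps2$ for some $j<J$.

Apply Lemma \ref{l:cone} to $u(-t,-x)$ with $\nu=\eps^{2/3}$, starting from a near maximum of $\tilde\Phi_{j+1}$ at a very large time $t_0$. For $u$, the cone runs backwards in time, and its axis has speed $\lambda\geq\lambda_{i+1}+6\gamma$. The axis meets the ray of speed $\lambda_i$ at a time $t_1\geq t_0/11$. (If it starts to the left of this ray, take $t_1=t_0$.) Until then the cone stays in $\mathcal O$, since $\eps^{2/3}\ll\eps^{1/2}$. Letting $t_0\to\infty$, we obtain
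\[
\tilde A_j\leq\lim_{t\to+\infty}\tilde\Phi_j(t,\lambda_it)+8\eps .
\]
After averaging over translates, this says that the left side of \eqref{upper} is at least $-C\gamma$ for $\lambda_it\leq X\leq\lambda_{i+1}t$ and $t$ large. So it is $O(\gamma)$ on this interval. Subtract its value at $X=\lambda_{i+1}t$. Since $u\to0$ in the two gaps, we obtain \eqref{aligned} for all $X$. \qed

\section{Two distant solitons}\label{s:pair}
Let $\lambda$ lie in a compact subset of $[\frac12,\infty)$, and let $\eta_1>0$ be small. For $N=1,2$, let $\NN_N$ be the set of functions within distance $\eta_1$ in $H^1$ of a sum $\sum_{j\leq N}\sigma_jQ_\lambda(\cdot-y_j)$, with $y_1-y_2\geq1/\eta_1$ if $N=2$. By the usual modulation argument (see \cite{MMT}), such a function has a decomposition
\begin{equation}\label{mod}
\sum_{j\leq N}R_j+r,\qquad R_j=\sigma_jQ_{c_j}(\cdot-x_j),\qquad\int rR_j=\int r\,\p_xR_j=0,
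\end{equation}
with $|c_j-\lambda|+\|r\|_{H^1}\lesssim\eta_1$. We put $a=\frac1{10}$, $z=x_1-x_2$ and
\[
N_1=\|e^{a(x-x_1)}r\|_{H^1},\qquad N_2=\|e^{-a(x-x_N)}r\|_{H^1}.
\]

\begin{proposition}\label{p:pair}
Let $\eta_1$ be small enough, $|p-3|\leq\eta_1$, and let $w$ solve \eqref{gkdv}.
\begin{enumerate}
\item[(a)] If $w(t)\in\NN_1$ for all $t\in\R$, and $N_1$ or $N_2$ is bounded, then $w$ is a soliton.
\item[(b)] If $w(t)\in\NN_2$ for all $t\in\R$, and $N_1,N_2$ are bounded, then $c_1-c_2$ is strictly monotone and $z\to+\infty$ as $t\to\pm\infty$.
\end{enumerate}
\end{proposition}

Part (a) is a form of the Liouville theorem of \cite{MM1}, and the interaction law in (b) is the one found in \cite{Mi,Ng}. We give a proof because $p$ is not an integer.

\begin{proof}
Let $L=-\p_y^2+\lambda-6\lambda\sech^2(\sqrt\lambda y)$ be the linearized operator for $p=3$. We use \cite[Theorem 4.2]{PW}, whose spectral hypothesis is verified there for (mKdV). In $L^2(e^{2ay}dy)$, the generalized kernel of $\p_yL$ is spanned by the derivatives of the soliton with respect to position and speed. The complementary spectral projection $\mathcal Q$ satisfies, for some $b>0$,
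\begin{equation}\label{PW}
\|e^{ay}e^{t\p_yL}\mathcal Q\phi\|_{H^1}\lesssim t^{-1/2}e^{-bt}\|e^{ay}\phi\|_{L^2},\qquad t>0 .
\end{equation}

\textbf{step 1} Size of $r$ in case (b). Here $o(1)$ refers to $\eta_1\to0$. Let $R=R_1+R_2$, $G=f(R)-f(R_1)-f(R_2)$ and $\zeta=e^{-0.9\sqrt\lambda z}$. Then
\begin{equation}\label{eqr}
\p_tr+\p_x\big(r_{xx}+f(R+r)-f(R)\big)=-\p_xG-\sum_j\big(\dot c_j\p_{c_j}R_j-(\dot x_j-c_j)\p_xR_j\big).
\end{equation}
The orthogonality conditions give $|\dot c_j|+|\dot x_j-c_j|\lesssim\min(\eta_1,N_1+N_2+\zeta)$. In the variable $y=x-x_1$, they also give $N_1\lesssim\|e^{ay}\mathcal Qr\|_{H^1}$, because $\frac d{dc}M(Q_c)\neq0$.

Write \eqref{eqr} as $\p_tr=\p_yLr+\mathcal R$. We claim that
\[
\|e^{ay}\mathcal Q\mathcal R\|_{L^2}\leq o(1)(N_1+N_2)+C\zeta .
\]
The term $\p_xG$ contributes $O(\zeta)$. For $|x-x_2|\geq z/4$, the coefficients of $r$ and $r_y$ in $\mathcal R$ are $o(1)$. For $|x-x_2|\leq z/4$ they are bounded, and $e^{a(x-x_1)}\leq e^{-az/2}e^{-a(x-x_2)}$. The modulation terms with $j=1$ gain a factor $o(1)$ from $\mathcal Q$, and those with $j=2$ gain $e^{-az}$. This proves the claim.

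By \eqref{PW} and the boundedness of $N_1$,
\[
N_1(t)\lesssim\int_{-\infty}^t(t-\tau)^{-1/2}e^{-b(t-\tau)}\big(o(1)(N_1+N_2)+\zeta\big)(\tau)\,d\tau .
\]
Applying this to $w(-t,-x)$ gives the same bound for $N_2$, with an integral over $\tau\geq t$. Since $\dot z=o(1)$, we have $\zeta(\tau)\leq\zeta(t)e^{b|t-\tau|/2}$. Estimating the finite quantity $\sup_\tau e^{-b|t-\tau|/2}(N_1+N_2)(\tau)$, we find
\[
N_1+N_2\lesssim\zeta,\qquad\mbox{and hence}\qquad\|r\|_{H^1}\lesssim\zeta e^{az/2}.
\]
In case (a), we may assume by symmetry that $N_1$ is bounded. The same argument gives $\sup N_1\leq o(1)\sup N_1$. Thus $r=0$, and $w$ is a soliton.

\smallskip
\textbf{step 2} The interaction. We differentiate $\int rR_1=0$. The main linear term vanishes, since $\p_x^3R_1+f'(R_1)\p_xR_1=c_1\p_xR_1$. By step 1 and $p\geq\frac52$,
\[
\dot c_1\int R_1\p_{c_1}R_1=\int G\,\p_xR_1+O(\zeta^2e^{az})=-\int f(R_1)\p_xR_2+O(e^{-1.4\sqrt\lambda z}).
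\]
Hence $\sigma_1\sigma_2\dot c_1$ is positive and comparable to $e^{-\sqrt{c_2}z}$. In the same way, $\sigma_1\sigma_2\dot c_2<0$. Since $c_1$ is bounded, $e^{-\sqrt{c_2}z}$ is integrable on $\R$. As $z$ is Lipschitz, $z\to+\infty$ at both ends.
\end{proof}

\section{Proof of the theorems}\label{s:end}
For the Main Theorem we scale to $c_*=1$. For $\delta$ small, we may then assume $m<12$. Fix $\frac12<s<s'<1$ with $m<12\sqrt s$, and fix $\eta_1$ small as in Section \ref{s:pair}. We choose $\gamma$ small next, and $\delta$ last.

Apply Proposition \ref{p:gap} and fix one group. We write $\lambda=\lambda_i$, $\omega=\omega_i$ and $u_G=\omega u$. By Lemma \ref{l:empty}, the quantities $M$, $E$, $S$ of $u_G(t)$ have limits $M_G$, $E_G$, $S_G$. Letting $X\to-\infty$ in \eqref{aligned} gives
\begin{equation}\label{ME}
-6E_G=\lambda M_G+O(\gamma).
\end{equation}

\subsection{Structure of a group}
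\begin{lemma}\label{l:str}
Either $u_G(t)\to0$ in $H^1$, or $u_G(t)\in\NN_1\cup\NN_2$ for all large $t$.
\end{lemma}

\begin{proof}
\textbf{step 1} Transport of mass. Use \eqref{mass} with
\[
\chi=\omega\,\frac1\ell\int_0^\ell\psi_\gamma(x-X-\lambda t-y)\,dy .
\]
The terms containing a derivative of $\omega$ are integrable in time by Lemma \ref{l:empty}. The other terms are $O(\gamma/\ell)$ by \eqref{aligned}. Take $\ell=1+\sqrt\gamma\,|t'-t|$. We obtain $Y=Y(\gamma,K)$ such that, for large $t,t'$ in either order and all $X$,
\begin{equation}\label{transport}
\int_{x>X+\lambda(t'-t)+\sqrt\gamma|t'-t|+Y}\omega u^2(t')\leq\int_{x>X}\omega u^2(t)+C\sqrt\gamma .
\end{equation}
The symmetric inequality holds for left half-lines.

\smallskip
\textbf{step 2} The edges. Fix $m_1=m_1(K)>0$ so small that a mass at most $12m_1$ on a unit interval forces $|u|\leq\eta$ there. If $M_G<3m_1$, then $|u|\leq\eta$ between the two gaps, and $u_G\to0$ by Lemma \ref{l:empty}.

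Otherwise, define $X_-(t)<X_+(t)$ by
\[
\int_{x<X_-}\omega u^2=\int_{x>X_+}\omega u^2=m_1 .
\]
Take $\gamma$ so small that $C\sqrt\gamma\leq m_1$ and $\sqrt\gamma<s'-s$. Then \eqref{transport} and its symmetric version give the hypothesis of Lemma \ref{l:tail}. The constant $C_0$ in that lemma is independent of $u$ and $p$.

\smallskip
\textbf{step 3} Compactness. Fix $\gamma$, and suppose that the lemma fails for solutions $u_n$ with $p_n\to3$, $p_n\neq3$. We may assume that the speeds of the groups converge, and we still call the limit $\lambda$. For each $n$, take a sequence of times tending to infinity at which $u_G\notin\NN_1\cup\NN_2$. Along a subsequence, $X_+-X_-\to z_n\in[0,\infty]$, and there are limit profiles $w_n^\pm$ at $X_\pm$. Let $U^\pm$ be their weak limits as $n\to\infty$.

The solutions $U^\pm$ are nonzero by \eqref{tails}. By Proposition \ref{p:lim}(a) and its time reversal, they are reflectionless, and each eigenvalue carries a mass at least $4\sqrt s>m/3$. So each of $U^\pm$ has at most two eigenvalues. Pass to the limit in \eqref{transport} and its symmetric version, using \eqref{tails}, and let $t'-t\to\pm\infty$. This shows that all the speeds of $U^\pm$ lie within $\sqrt\gamma$ of $\lambda$.

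Suppose first that $z_n$ is bounded. Then $w_n^+$ satisfies both $(D^-)$ and $(D^+)$ uniformly, and $U^+$ carries all the mass of the group. By Proposition \ref{p:lim}(b), for $\gamma$ small, $U^+$ is a soliton or a solution \eqref{same} with $\alpha'=O(\sqrt\gamma)$.

Suppose next that $z_n\to\infty$. Then the masses of $U^+$ and $U^-$ add, so both are solitons. The rest of the group has mass at most $m-8\sqrt s<4\sqrt s$.

In both cases, take a diagonal sequence of times, and let $r_n$ be $u_G$ minus these one or two profiles. Mass and energy decouple, so \eqref{ME} gives
\[
-6E(r_n)=\lambda M(r_n)+O(\sqrt\gamma).
\]
The sharp Gagliardo--Nirenberg inequality for $p=3$ gives
\[
-6E(r_n)\leq\tfrac1{16}M(r_n)^3+o(1)\leq sM(r_n)+o(1).
\]
Since $\lambda\geq s'>s$, we get $M(r_n)\lesssim\sqrt\gamma$, and then $\|r_n\|_{H^1}^2\lesssim\sqrt\gamma$. These constants do not depend on $\gamma$. If $\gamma$ is small in terms of $\eta_1$, it follows that $u_G\in\NN_1\cup\NN_2$ at the chosen times. This is a contradiction.
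\end{proof}

\subsection{Proof of the Main Theorem}
Assume that $u_G\not\to0$. Since the mass converges, $u_G(t)\in\NN_N$ for one fixed $N$ and all large $t$. Decompose $u_G$ as in \eqref{mod}. Then $|\dot x_j-\lambda|\lesssim\eta_1$, so Lemma \ref{l:tail} applies with $X_+=x_1$ and $X_-=x_N$. Since $2a<\frac14$, \eqref{tails} shows that $N_1$ is bounded for limit profiles at $x_1$, and that $N_2$ is bounded for limit profiles at $x_N$. Whenever the limit profile at $x_j(t_n)$ is a soliton, the modulation equations give $\dot x_j(t_n)-c_j(t_n)\to0$.

\smallskip
\textbf{step 1} One soliton. If $N=1$, every limit profile at $x_1$ is a soliton $\sigma_1Q_c$, by Proposition \ref{p:pair}(a). We use \eqref{tails} and the convergence in $H^1_{\rm loc}$ at almost every time. They give $M_G=M(Q_c)$ and $E_G=E(Q_c)$. So $c$ does not depend on the sequence, and $u_G(t,\cdot+x_1(t))\to\sigma_1Q_c$ in $H^1$.

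\smallskip
\textbf{step 2} No remainder between two distant solitons. Let $N=2$, and let $t_n\to\infty$ with $z(t_n)\to\infty$ and $c_j(t_n)\to c_j$. The limit profiles at $x_1$ and $x_2$ are solitons, by Proposition \ref{p:pair}(a). We claim that
\begin{equation}\label{sum}
M_G=M(Q_{c_1})+M(Q_{c_2}),\qquad S_G=S(Q_{c_1})+S(Q_{c_2}).
\end{equation}
By decoupling, the differences between the two sides are $\varrho=\lim M(r(t_n))$ and $\varrho'=\lim S(r(t_n))$. Since $r$ is small, $\varrho'\gtrsim\limsup\|r(t_n)\|^2_{H^1}\geq\varrho\geq0$.

Fix $y$ large. Follow the line of speed $\frac14$ from $(t_n,x_1(t_n)-y)$ until the time $t_n'$ at which it reaches $x_2+y$. We have $t_n'-t_n\lesssim z(t_n)$ and $|\dot z|\lesssim\eta_1$, so $z(t_n')\to\infty$. Let $c_2'$ be a limit of $c_2(t_n')$. Bounded shifts of $t_n$ and $t_n'$ do not change $c_1,c_2,c_2'$. In particular, $c_2'$ does not depend on $y$, and we may assume convergence in $H^1_{\rm loc}$ at both times.

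Along the segment, the distances to $x_1$ and $x_2$ vary at rates bounded away from zero. So the error in \eqref{mono} integrates to $O(e^{-y/4})+o(1)$. Using \eqref{tails}, and letting $n\to\infty$ and then $y\to\infty$, we obtain
\[
M_G-M(Q_{c_2'})\leq M(Q_{c_1}),\qquad S_G-S(Q_{c_2'})\leq S(Q_{c_1}).
\]
The first inequality gives $c_2'\geq c_2$. Now $\frac d{dc}S(Q_c)=(\frac1{12}-\frac c2)\frac d{dc}M(Q_c)<0$ for $c>\frac16$. Hence the second inequality gives $\varrho'\leq S(Q_{c_2'})-S(Q_{c_2})\leq0$. This proves \eqref{sum}, and also $r(t_n)\to0$ in $H^1$.

We have $E(Q_c)=-C_pM(Q_c)^{\frac{p+3}{5-p}}$, which is a strictly concave function of the mass. Therefore \eqref{sum} determines the unordered pair $\{c_1,c_2\}$.

\smallskip
\textbf{step 3} The distance tends to infinity. Suppose that $z(t_n)$ is bounded for some $t_n\to\infty$. The limit profile satisfies the hypotheses of Proposition \ref{p:pair}(b). So, at one end of time at least, its two solitons separate with distinct limit speeds. By a diagonal argument, the pair determined by \eqref{sum} consists of two distinct speeds. By step 2, $|\dot z|$ is then bounded below whenever $t$ and $z$ are large. But $z$ is unbounded and has a bounded subsequence, so it has arbitrarily large local maxima. This is a contradiction.

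Thus $z\to+\infty$. By step 2 and continuity, the speeds $c_j(t)$ converge, $r\to0$ in $H^1$, and $\dot x_j-c_j\to0$.

\smallskip
\textbf{step 4} Conclusion. Summing over the groups, we find that $u$ resolves into solitons in the region $x>\lambda_1t$, where $\lambda_1<1$. Each soliton has speed at least $s'$, so there are at most two for $\delta$ small. Discarding those of speed less than $1$ gives \eqref{main}. To obtain \eqref{lower}, choose $i$ with $1\leq\lambda_i\leq1+54\gamma$. Let $X\to-\infty$ and $t\to+\infty$ in \eqref{upper}, and take $\gamma$ and $\delta$ small in terms of $\theta$. \qed

\subsection{Proof of Theorem \ref{th:br}}
We scale to $v=1$ and take $s=\frac34$. Suppose that there are such solutions $u_n$, with $\delta_n\to0$. Let $X(t)$ be the center of a breather within $2\delta_n$ of $u_n(t)$. For large $n$, we have $|u_n|\leq\eta$ for $|x-X(t)|\geq C$.

Fix $\ell$ large. By continuity of the flow, $|X(t+\tau)-X(t)-\tau|\leq C$ for $0\leq\tau\leq\ell$ and $n$ large, with $C$ independent of $\ell$. Iterating, we get
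\[
|X(t')-X(t)-(t'-t)|\leq\tfrac14|t'-t|+C .
\]
So $\frac12$ and $2$ are gaps, by Lemma \ref{l:empty}, and Lemma \ref{l:tail} applies with $X_\pm=X$. A limit profile $w_n$ of $u_n$ at $X$ therefore satisfies $(D^\pm)$ uniformly in $n$. A subsequence of $w_n$ converges to a translate of $B_{\alpha,\beta}$. This contradicts Proposition \ref{p:lim}(b). \qed

\subsection{Proof of Theorem \ref{th:thr}}
The mass and energy give a uniform $H^1$ bound, and $2M(Q)\to8<12/\sqrt2$ as $p\to3$. So the Main Theorem applies with $c_*=\frac12$ and $\theta$ small. For $\delta$ small, \eqref{lower} gives
\[
\sum_j4\sqrt{c_j}\,(c_j-\tfrac12)\geq4-2\theta .
\]
In particular $N\geq1$. If $c_1>1$, then conservation of mass gives (ii).

If $c_1\leq1$, then $N=2$ and $c_j=1-O(\theta)$. Let $r$ be $u$ minus the two solitons. We have $M(r)\to\varrho=O(\theta)$. Since $dE(Q_c)=-\frac c2\,dM(Q_c)$, we also have $\lim E(r)\leq-\frac14\varrho$. But $E(r)\geq-CM(r)^{\frac{p+3}{5-p}}$. For $\theta$ small, this forces $\varrho=0$. Then $c_1=c_2=1$ and $r\to0$ in $H^1$, which is (i).

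Suppose now that (i) holds in both time directions. By modulation, $\dot x_j\to1$ at both ends. Take $\lambda_0=1-\gamma$, $\mathcal O=\R^2$ and $A_j=\sup_{\R^2}\Phi_j$. Choose $j<J$ as in the proof of Proposition \ref{p:gap}, and apply Lemma \ref{l:cone}. The resulting line has speed less than $1$, so asymptotically the whole solution lies on its right. Since $-6E(u)-M(u)=O(|p-3|)$, we obtain
\[
\int\psi_\gamma(x-X)\big(h(u)-u^2\big)\leq C\gamma\qquad\mbox{for all }(t,X)\in\R^2 .
\]
The same argument for $u(-t,-x)$ gives the lower bound $-C\gamma$. Thus \eqref{aligned}, and hence \eqref{transport}, holds for all times, with $\omega=1$ and $\lambda=1$.

The proof of Lemma \ref{l:tail} now gives \eqref{tails} on the whole line, and $(D^\pm)$, at every time $t$. Indeed, the lines of speed $\frac14$ can be followed to $t'=\pm\infty$, where the boundary terms vanish by (i). Step 3 in the proof of Lemma \ref{l:str} then applies with translates of $u$ in place of limit profiles. It gives $u(t)\in\NN_2$ for all $t\in\R$, and the tail bounds show that $N_1$ and $N_2$ are bounded. By Proposition \ref{p:pair}(b), $c_1-c_2$ is strictly monotone. This is impossible, since it tends to $0$ at both ends. \qed

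\end{document}
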